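\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\mbf}{\mathbf}
\newcommand{\mbb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\loc}[1]{|#1|_{\mathrm{loc}}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\allowdisplaybreaks[4]

\begin{document}

\title[Calabi--Yau varieties and $p$-adic Gamma classes]{Calabi--Yau varieties, $p$-adic Gamma classes and quantum difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

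\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n$ with vanishing first Chern class. We show that the Frobenius intertwiner of its Dubrovin connection, normalised by the $p$-adic Gamma class, is the degeneration limit of a bounded intertwiner built from the quantum difference equation. It therefore has bounded denominators for every prime $p$. This proves the $p$-adic Gamma conjecture of Bai, Lee and Pomerleano for projective Calabi--Yau varieties of any dimension. For $p>n$ the quantum cohomology of $X$ is a Fontaine--Laffaille module.
\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

\subsection{Frobenius intertwiners and quantum difference equations of Calabi--Yau varieties}

In this paper we use the quantum difference equation to study the arithmetic of the Dubrovin connection. Throughout, $p$ is a prime and $X$ is a connected smooth complex projective variety of dimension $n$ with $c_1(T_X)=0$ in $H^2(X,\mbb Q)$.

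The Dubrovin connection acts on $H^{even}(X,\mbb Q)[[Q]]$ by
\begin{equation}
\nabla_D=\partial_D+D*_Q,\qquad \partial_DQ^d=(D\cdot d)Q^d,\qquad D\in H^2(X,\mbb Z),
\end{equation}
where $*_Q$ is the small quantum product. A \textbf{Frobenius intertwiner} is an invertible matrix series $\Phi(Q)$ over $\mbb Q_p$ which identifies $\nabla$ with its pullback under $Q^d\mapsto Q^{pd}$:
\begin{equation}\label{frob-eq}
\partial_D\Phi+(D*_Q)\,\Phi=p\,\Phi\,(D*_{Q^p}).
\end{equation}
It is determined by its constant term. With the conventions of \cite{BPS25}, we take
\begin{equation}\label{frob-const}
\Phi(0)=\Gamma_p(T_X)\,p^{-\mu},\qquad \Gamma_p(T_X)=\prod_i\Gamma_p(x_i).
\end{equation}
Here $\mu$ acts by $j$ on $H^{2j}(X)$, the $x_i$ are the Chern roots of $T_X$, and $\Gamma_p$ is the Taylor series at $0$ of Morita's $p$-adic Gamma function.

Solving \eqref{frob-eq} order by order requires division by $D\cdot d$, so there is no evident bound for the denominators of $\Phi$. The \textbf{$p$-adic Gamma conjecture} of Bai, Lee and Pomerleano \cite[Conjecture 1.7(1)]{BLP26} predicts that for a Calabi--Yau manifold they are bounded. They proved this, together with the Fontaine--Laffaille property, for threefolds and $p>3$.

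The quantum difference equation of $X$ has the form \cite{GT14,IMT15}
\begin{equation}\label{qde}
\mc L^{-1}\,\mbf S(q,q^{\mc L}Q)=\mbf S(q,Q)\,\mbf M_{\mc L}(q,Q),\qquad \mc L\in\operatorname{Pic}(X),
\end{equation}
where $q^{\mc L}$ multiplies $Q^d$ by $q^{c_1(\mc L)\cdot d}$. Its fundamental solution $\mbf S$ is a generating series of holomorphic Euler characteristics, so it is integral by construction. We carry this integrality through the limit $q\to1$.

\subsection{Main result}

We write $f^{[w]}$ for the component of an operator $f$ which raises $\mu$ by $w$. The first result is a $q$-deformation of $\Phi$. It involves a $q$-deformation $\mbf C(q)$ of the $p$-adic Gamma class, see Definition \ref{def-C}.

\begin{thm}{(See Theorem \ref{q-frobenius})}
There is a unipotent matrix series $G(q,Q)$, with coefficients meromorphic on the $p$-adic disc $|q-1|<1$, such that $\Psi=\mbf SG$ has the following property. For
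\begin{equation}
\mbf F(q,Q)=\Psi(q,Q)^{-1}\,\mbf C(q)\,\Psi(q^p,Q^p),
\end{equation}
each $(1-q)^w\mbf F^{[w]}$ has entries in $\mbb Z_p[[q-1]][[Q]][1/p]$, and in $\mbb Z_p[[q-1]][[Q]]$ if $p>n$. Moreover
\begin{equation}
\lim_{q\to1}(1-q)^{\mu}\,\mbf F(q,Q)\,(1-q)^{-\mu}=\Phi(Q)\,p^{\mu}.
\end{equation}
\end{thm}

The conjecture for projective varieties follows, in all dimensions and at all primes.

\begin{thm}{(See Theorem \ref{gamma-conjecture})}
The entries of $\Phi$ and $\Phi^{-1}$ lie in $\mbb Z_p[[Q]][1/p]$.
\end{thm}

For $p>n$ we obtain the exact denominators.

\begin{thm}{(See Theorem \ref{fontaine-laffaille})}
If $p>n$, then $\Phi\,p^\mu$ is an automorphism of $(H^{even}(X,\mbb Z_p)/\mathrm{torsion})[[Q]]$. With the Dubrovin connection, the degree filtration and the Frobenius $p^n\Phi$, this is a Fontaine--Laffaille module.
\end{thm}

For $n=3$ the series $\Phi$ is linear in the Gromov--Witten invariants, and these statements reduce to the integrality of the genus zero Gopakumar--Vafa numbers. For $n\geq4$ it is nonlinear. For $n\geq5$ the Gamma class interacts with the curve counts, and changing it can destroy boundedness (Section \ref{example}). Frobenius structures on the mirror side were related to instanton numbers in \cite{KSV06}, and their constant terms were computed or predicted for particular Picard--Fuchs equations in \cite{K22,COS21,BV23}. To our knowledge, for $n\geq4$ the conjecture was accessible only through such explicit mirrors. The conjecture of \cite{BPS25} for monotone manifolds concerns overconvergence and is a different statement. Our proof uses algebraic quantum $K$-theory, so it does not cover the non-projective symplectic manifolds allowed in \cite{BLP26}.

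The strategy comes from Zhu's work on the instanton moduli space \cite{Z24}, which builds on \cite{S21}. There, a transport matrix of the Dubrovin connection is found by forming a ratio of two solutions of the quantum difference equation and then degenerating. We do this for the solutions with steps $q$ and $q^p$. Smirnov \cite{S24} introduced such a ratio for $T^*\mbb P^{N}$, with Koblitz's $q$-Gamma function \cite{K80} as constant term. A cancellation of poles at roots of unity in a related ratio was found for quiver varieties in \cite{KS24}. The relation between integrality in quantum $K$-theory and Gopakumar--Vafa integrality is due to \cite{JM19,CL22}. Our main geometric input is the adelic characterisation of Givental and Tonita \cite{GT14}.

The difficulty is that at a root of unity $\mbf S$ degenerates to a solution of the \emph{big} Dubrovin connection, at a point which depends on the order of the root. The poles of the two solutions therefore do not match. The matrix $G$ moves these points to the origin at all $p$-power roots of unity at once, and the new step is to do so without losing integrality.

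\subsection{Outline of the paper}

Section two treats the Dubrovin connection. Section three computes the degeneration of $\mbf S$ at every root of unity. Section four contains the $p$-adic function theory and the construction of $\mbf C(q)$. In section five we construct $G$, and in section six we deduce the conjecture.

\section{\textbf{Dubrovin connection over a Calabi--Yau variety}}

\subsection{Notation}

Put $H_j=H^{2j}(X,\mbb Q)$ and $H=\bigoplus_jH_j$. Let $H_{\mbb Z}\subset H$ be the image of integral cohomology. The component of $\sigma\in H$ in $H_j$ is $\sigma^{(j)}$. Classes act on $H$ by cup product. An operator has \textbf{weight} $w$ if it maps each $H_j$ to $H_{j+w}$. We call $f$ \textbf{unipotent} if $f=1+\sum_{w=1}^nf^{[w]}$.

Series in $Q$ are sums $f=\sum_d[f]_dQ^d$ over effective classes $d\in H_2(X,\mbb Z)$, and $f(Q^m)=\sum_d[f]_dQ^{md}$. The degree of $d$ is measured by a fixed ample class. For a vector or matrix series $f$, let $|f|$ be the supremum of the $p$-adic absolute values of all its coefficients in a homogeneous basis of $H_{\mbb Z}$.

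The following convention lets us prove boundedness and integrality together.

\begin{defn}
We write $a\lesssim1$ if $a$ is at most a constant which depends only on $X$ and $p$, and which can be taken to be $1$ when $p>n$.
\end{defn}

\subsection{Fundamental solution and Frobenius intertwiner}

Let $e_a,e^a$ be dual bases of $H$ for the Poincar\'e pairing. For $\sigma\in H[[Q]]$ with $\sigma(0)\in H_{\geq2}$ define
\begin{equation}
S_\sigma(z,Q)v=v+\sum_{(d,k)\neq(0,0)}\sum_a\frac{Q^d}{k!}\Big\langle\frac{e_a}{z-\psi},v,\sigma,\dots,\sigma\Big\rangle_{0,k+2,d}\,e^a,
\end{equation}
and put $S(Q)=S_0(1,Q)$. We use the standard identities (see \cite{CG07})
\begin{equation}\label{S-identities}
\begin{gathered}
z\partial_vS_\sigma=S_\sigma\,(v*_\sigma),\qquad (S_\sigma(-z)u,S_\sigma(z)v)=(u,v),\\
\partial_DS+DS=S\,(D*_Q),\qquad S_\sigma1=1+\sigma/z+O(z^{-2}).
\end{gathered}
\end{equation}
Here $*_\sigma$ is the big quantum product and $\partial_v$ is the derivative in $\sigma$ along $v$. At $Q=0$ we have $S_\sigma=e^{\sigma(0)/z}$.

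Since $c_1(T_X)=0$, the virtual dimension is $n-1+k$ for all $d$. Hence a term with the power $z^{-s}$ and insertions $\sigma^{(j_1)},\dots,\sigma^{(j_k)}$ has weight
\begin{equation}\label{weight}
w=s+\sum_{i=1}^k(j_i-1).
\end{equation}
Equivalently,
\begin{equation}\label{homogeneity}
c^{\mu}S_\sigma(cz,Q)c^{-\mu}=S_{c^{\mu-1}\sigma}(z,Q).
\end{equation}

\begin{lem}\label{theta}
The unique solution of \eqref{frob-eq}, \eqref{frob-const} is $\Phi=\Theta\,p^{-\mu}$, where $\Theta$ is the unipotent series
\begin{equation}
\Theta(Q)=S_0(1,Q)^{-1}\,\Gamma_p(T_X)\,S_0(p,Q^p).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{homogeneity}, $\Theta p^{-\mu}=S(Q)^{-1}\Phi(0)S(Q^p)$. This solves \eqref{frob-eq} by \eqref{S-identities} and $D\Phi(0)=p\Phi(0)D$. For $D$ ample and $d\neq0$, the map $f\mapsto(D\cdot d)f+Df-pfD$ is a nonzero scalar plus a nilpotent map. So $[\Phi]_d$ is determined by the coefficients of smaller degree.
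\end{proof}

\subsection{Transport in the big quantum cohomology}

We need the following known fact about primary invariants.

\begin{thm}\label{primary}
For $k\geq3$ and $\gamma_1,\dots,\gamma_k\in H_{\mbb Z}$, the invariant $\langle\gamma_1,\dots,\gamma_k\rangle_{0,k,d}$ is an integer.
\end{thm}

It holds because $X$ is semipositive \cite{RT97}. More precisely, for $n\geq3$ and $d\neq0$, Ionel and Parker \cite[\S9]{IP18} express the invariant as $\sum_{d=ld'}l^{k-3}n_{d'}(\gamma_1,\dots,\gamma_k)$ with integers $n_{d'}$. For $n\leq2$ and $d\neq0$ it vanishes. The symplectic and algebraic invariants agree by \cite{Si99}.

For $m\geq1$ we write $\sigma_m=m^{\mu-1}\sigma(Q^m)$.

\begin{lem}\label{transport}
Let $\sigma\in H_{\geq2}[[Q]]$ and $V_m=S_0(m\ep,Q^m)^{-1}S_{\sigma_m}(m\ep,Q^m)$. Then $V_m$ is unipotent, $V_m^{[1]}=0$, and for $w\geq2$
\begin{equation}
V_m^{[w]}=\frac{m^{w-2}}{\ep}\,\big(\sigma^{(w)}(Q^m)*_{Q^m}\big)+V',
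\end{equation}
where $V'$ involves only $\ep^{-1},\dots,\ep^{-w}$. If $|\sigma^{(j)}|\lesssim1$ for all $j<w$, then $|V'|\lesssim1$, uniformly in $m$.
\end{lem}
\begin{proof}
Integrating the first equation of \eqref{S-identities} along $t\sigma$ gives
\[
S_0(z,Q)^{-1}S_\sigma(z,Q)=\sum_{s\geq0}z^{-s}\int_{0<t_1<\dots<t_s<1}(\sigma*_{t_1\sigma})\cdots(\sigma*_{t_s\sigma})\,dt_1\cdots dt_s.
\]
A term with $s\geq1$ has $k\geq s$ insertions $\sigma^{(j_i)}$, all with $j_i\geq2$, and its weight is \eqref{weight}. In particular $k\leq w-1\leq n-1$. The term is a product of primary invariants with at least three insertions, divided by a product of positive integers not exceeding $k$. The only term of weight $w$ containing some $\sigma^{(j)}$ with $j\geq w$ is $z^{-1}\sigma^{(w)}*_Q$.

In $V_m$ the power $z^{-s}$ becomes $m^{\sum(j_i-1)-s}\ep^{-s}$. The exponent of $m$ is at least $k-s\geq0$. Now apply Theorem \ref{primary}.
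\end{proof}

\section{\textbf{Quantum difference equation and its degeneration at roots of unity}}

\subsection{The $K$-theoretic fundamental solution}

Let $K^0(X)$ be topological $K$-theory. We identify $K^0(X)\otimes\mbb Q$ with $H$ by the Chern character. The pairing becomes $(u,v)_K=\int_X\td(T_X)uv$, and the $m$-th Adams operation becomes $m^\mu$.

The lattices $\ch K^0(X)$ and $H_{\mbb Z}$ are commensurable. They agree over $\mbb Z_p$ when $p>n$. Indeed, the denominators of $\ch$ divide $n!$, and the first Atiyah--Hirzebruch differential which can be nonzero at $p$ has degree $2p-1>2n$.

With dual bases $E_a,E^a$ for $(\,,\,)_K$ and the $K$-theoretic Gromov--Witten invariants of \cite{L04}, put
\begin{equation}
\mbf S(q,Q)v=v+\sum_{d\neq0}\sum_aQ^d\Big\langle\frac{E_a}{1-qL},v\Big\rangle^K_{0,2,d}E^a.
\end{equation}
We recall three properties \cite{L04,GT14,IMT15}.
\begin{itemize}
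\item[(K1)] For $d\neq0$, $[\mbf S]_d$ is a rational function of $q$ with poles only at roots of unity, and it vanishes at $\infty$. Its Taylor coefficients at $q=0$ are the operators $v\mapsto\mathrm{ev}_{1*}(\mc O^{vir}\otimes L^k\otimes\mathrm{ev}_2^*v)$, which preserve $\ch K^0(X)$.
\item[(K2)] For $d\neq0$, $(1-q)[\mbf S]_d1$ vanishes at $q=\infty$. This is the string equation.
\item[(K3)] $(\mbf S(q^{-1},Q)u,\mbf S(q,Q)v)_K$ does not depend on $q$.
\end{itemize}

\subsection{Brief review of the adelic characterisation}

From now on $m$ denotes the order of the root of unity $\zeta$. For a function $f(q)$, we write $f_\zeta$ for the Laurent expansion of $f(\zeta e^{-\ep})$ in $\ep$. A series is \textbf{regular} if it contains no negative powers of $\ep$.

Put $s_1(x)=\log\frac{x}{1-e^{-x}}$, and $s_\eta(x)=-\log(1-\eta e^{-x})$ for $\eta\neq1$. Only their derivatives will occur. Let $B_j(t)$ be the Bernoulli polynomials and $B_j=B_j(0)$, so that $s_1^{(j)}(0)=-B_j/j$ for $j\geq1$. Define
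\begin{equation}\label{U}
U_\zeta(\ep)=\exp\Big(-\sum_{k=2}^n\ch_k(T_X)\sum_{j\geq0}\frac{(m\ep)^{j-1}}{j!}\sum_{a=1}^mB_j\Big(\frac am\Big)s_{\zeta^a}^{(j+k-1)}(0)\Big).
\end{equation}
This is the Euler--Maclaurin expansion at $q=\zeta e^{-\ep}$ of
\begin{equation}\label{U-product}
\prod_i\prod_{r\geq1}\frac{x_i+rm\ep}{1-q^re^{-x_i}},
\end{equation}
in which the denominators are grouped by the residue $a$ of $r$ modulo $m$. In such expansions we omit the scalar factor, and the term $k=1$ vanishes because $c_1(T_X)=0$. The identity $B_j(1-t)=(-1)^jB_j(t)$ gives
\begin{equation}\label{U-unitary}
U_\zeta(\ep)\,U_{\zeta^{-1}}(-\ep)=\td(T_X)^{-1},
\end{equation}
since all terms cancel except those with $a=m$, $j=1$.

Let $\mc J(t)$ be the big $K$-theoretic $J$-function. Its derivative at $t=0$ along $v\in H$ is $\mbf Sv$. Let $\mc L^H$ be Givental's cohomological cone. Its tangent spaces are $S_\tau(\ep,Q)\mc H_+$, where $\mc H_+=(H\otimes\mbb C)[[\ep]][[Q]]$ \cite{CG07}.

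\begin{thm}[\cite{CG06}, \cite{GT14}, in the form of {\cite[Theorem 2.1]{T18}}]\label{adelic}\
\begin{enumerate}
\item The expansion $\mc J(t)_1$ lies on the cone $U_1\mc L^H$.
\item Write the tangent space to this cone at $\mc J(0)_1$ as $Z(\ep,Q)\mc H_+$. For $m>1$,
\[
\mc J(t)_\zeta\in\kappa_m\,\Delta_\zeta\,m^\mu Z(m^2\ep,Q^m)\,\mc H_+.
\]
Here $\Delta_\zeta$ is the Euler--Maclaurin expansion of
\[
\prod_i\prod_{r\geq0}\frac{1-q^{m^2r}e^{-mx_i}}{1-q^re^{-x_i}},
\]
and $\kappa_m$ is an invertible cohomology class depending only on $m$.
\end{enumerate}
\end{thm}

The constant $\kappa_m$ accounts for the identification of the pairings of the twisted theories, and it is not displayed in \cite{T18}. Leaving it unspecified only weakens the statement. We fix the normalisation below by means of (K3).

\subsection{Degeneration limit at a root of unity}

\begin{prop}\label{factorisation}
There is $\tau\in H_{\geq2}[[Q]]$, with
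\begin{equation}\label{tau0}
\tau(0)=-\sum_{k=2}^n\frac{B_{k-1}}{k-1}\ch_k(T_X),
\end{equation}
such that for every root of unity $\zeta$
\begin{equation}\label{local-form}
\mbf S_\zeta=U_\zeta(\ep)\,S_{\tau_m}(m\ep,Q^m)\,R_\zeta
\end{equation}
with $R_\zeta$ regular. All four series in \eqref{local-form} are unipotent.
\end{prop}
\begin{proof}
\emph{The point $\zeta=1$.} Differentiating Theorem \ref{adelic}(1) at $t=0$ gives \eqref{local-form} for some $\tau$ and a regular $R_1$. At $Q=0$ we get $R_1=(U_1e^{\tau(0)/\ep})^{-1}$. This is a regular unipotent series, so its inverse and its logarithm are regular. Hence $R_1^{-1}$ is regular and \eqref{tau0} holds. In particular we may take $Z=\mbf S_1$.

The series $S_\tau^{-1}S_{\tau'}=1+O(\ep^{-1})$ is regular only if it equals $1$, and then $\tau=\tau'$. So $\tau$ is unique. It is therefore fixed by all automorphisms of $\mbb C$, and has rational coefficients.

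\emph{The other points.} Put $N(\ep)=S_{\tau_m}(m\ep,Q^m)$. The class $m^\mu U_1(m^2\ep)m^{-\mu}$ is the expansion of $\prod_i\prod_{r\geq1}m(x_i+rm\ep)/(1-q^{m^2r}e^{-mx_i})$. Its product with $\Delta_\zeta$ is therefore \eqref{U-product} times the constant factor with $r=0$. Differentiating Theorem \ref{adelic}(2) and using \eqref{homogeneity}, we obtain
\[
\mbf S_\zeta=\kappa\,U_\zeta(\ep)N(\ep)R'_\zeta(\ep).
\]
Here $\kappa$ is a constant class depending only on $m$, scaled so that $\kappa^{(0)}=1$, and $R'_\zeta$ is regular. Its inverse is regular too, because $R'_\zeta$ is unipotent at $Q=0$. By \eqref{U-unitary} and \eqref{S-identities},
\[
(\mbf S(q^{-1},Q)u,\mbf S(q,Q)v)_K=\big(R'_{\zeta^{-1}}(-\ep)u,\;N^{-1}\kappa^2N\,R'_\zeta(\ep)v\big).
\]
By (K3), $N^{-1}\kappa^2N$ is regular. Both $\kappa$ and $\kappa^{-1}$ are polynomials in the unipotent class $\kappa^2$. So $R_\zeta=N^{-1}\kappa NR'_\zeta$ is regular with regular inverse, and \eqref{local-form} holds.

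\emph{Unipotence.} Let $\mf n$ be the space of operators $f$ which have only positive weights and satisfy $f1\in H_{\geq2}$. It is closed under products. We have $U_\zeta\in1+\mf n$. By \eqref{S-identities} and \eqref{weight}, $S_\sigma\in1+\mf n$ whenever $\sigma\in H_{\geq2}[[Q]]$.

We show by induction on the degree of $d\neq0$ that $[\tau]_d\in H_{\geq2}$ and $[\mbf S]_d\in\mf n$. By the induction hypothesis, all series in \eqref{local-form} lie in $1+\mf n$ in smaller degrees. The class $[\tau]_d$ enters the $Q^d$-coefficient of $U_\zeta N$ only if $m=1$, through the term $[U_1N]_0[\tau]_d/\ep$. Also $[U_\zeta N]_0=[R_\zeta]_0^{-1}$ is a regular multiplication operator.

It follows that, modulo $\mf n$, the function $[\mbf S]_d$ has no pole at $\zeta\neq1$ and has polar part $[\tau]_d/\ep$ at $\zeta=1$. By (K1), $[\mbf S]_d\equiv[\tau]_d/(1-q)$ modulo $\mf n$. Apply this to $1\in H$. Then (K2) gives $[\tau]_d\in H_{\geq2}$, and hence $[\mbf S]_d\in\mf n$.
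\end{proof}

The case $\zeta=1$ is the usual degeneration of \eqref{qde} to the Dubrovin connection.

\begin{cor}
For $q=e^{-\ep}$ we have $\ep^\mu\mbf S\ep^{-\mu}=S(Q)+O(\ep)$ and $\ep^\mu\mbf M_{\mc L}\ep^{-\mu}=1-\ep\,(c_1(\mc L)*_Q)+O(\ep^2)$.
\end{cor}
\begin{proof}
After conjugation by $\ep^\mu$, the factors $U_1$ and $R_1$ become $1+O(\ep)$, and the middle factor becomes $S_{\ep^{\mu-1}\tau}(1,Q)$. The second formula then follows from \eqref{qde} and \eqref{S-identities}.
\end{proof}

\section{\textbf{The $p$-adic disc and the $q$-Gamma class}}

\subsection{Meromorphic functions with poles at roots of unity}

From now on all roots of unity lie in $\mbb C_p$ and have $p$-power order. Put $\theta=p^{-1/(p-1)}$. Let $\mc O$ be the ring of series in $\mbb Q_p[[q-1]]$ which converge for $|q-1|<1$, and let $\mc M=\mc O[1/\log q]$. The zeros of $\log q$ are exactly these roots of unity, and they are simple.

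For $0<\rho<1$, the multiplicative norm $|\sum a_i(q-1)^i|_\rho=\max|a_i|\rho^i$ extends to $\mc M$. Put
\begin{equation}
\|f\|=\limsup_{\rho\to1}|f|_\rho.
\end{equation}
Where finite, this is a submultiplicative ultrametric seminorm. On rational functions it is the Gauss norm. It is invariant under $q\mapsto q^p$, since $|f(q^p)|_\rho=|f|_{\rho^p}$ for $\rho>\theta$.

Let $\Pi_m$ be the $m$-th cyclotomic polynomial, and let $\Tr$ be the trace from $\mbb Q_p(\zeta)$ to $\mbb Q_p$. For $m\geq p$ we have
\begin{equation}\label{cyclotomic}
|\Pi_m|_\rho\geq|\Pi_m(1)|=p^{-1},\qquad \Tr\mbb Z_p[\zeta]\subset(m/p)\mbb Z_p.
\end{equation}

A Laurent series $f=\sum_{l\geq-w}c_l\ep^l$ is \textbf{$(w,M)$-bounded} if $|c_l|\theta^{w+l}\leq M$ for all $l$. Equivalently, $\ep^wf$ is analytic and bounded by $M$ on the disc $|\ep|<\theta$. On this disc $|1-e^{-\ep}|=|\ep|$, while distinct roots of unity are at distance at least $\theta$. Therefore, for any two roots of unity $\zeta,\eta$,
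\begin{equation}\label{basic-bound}
\text{the expansion of }(1-q/\eta)^{-1}\text{ at }\zeta\text{ is }(1,1)\text{-bounded.}
\end{equation}

\begin{lem}\label{few-poles}
Let $f\in\mc M$ and $\|f\|\leq M$.
\begin{enumerate}
\item If $f$ has finitely many poles, then $|\sum_\zeta\Res_\zeta f\,dq/q|\leq M$.
\item Suppose that the only pole of $f$ is $q=1$, of order at most $w$. Then the Taylor coefficients of $(1-q)^wf$ at $q=1$ are bounded by $M$, and every $f_\zeta$ is $(w,M)$-bounded.
\end{enumerate}
\end{lem}
\begin{proof}
In both cases $f=\sum_{i\in\mbb Z}a_i(q-1)^i$ on an annulus $\rho_0<|q-1|<1$. We have $|a_i|\rho^i\leq|f|_\rho$, and so $|a_i|\leq M$. The same holds for $f/q$, whose coefficient of $(q-1)^{-1}$ is the sum of the residues. This proves (1) and the first claim of (2). The second claim follows from \eqref{basic-bound}.
\end{proof}

\begin{lem}\label{mittag-leffler}
Let $1\leq w\leq n$. For each $\zeta$ let $P_\zeta\in\ep^{-1}\mbb Q_p(\zeta)[\ep^{-1}]$ be $(w,M)$-bounded, and assume that this family is Galois equivariant. Then there is $f\in\mc M$, depending linearly on the family, such that each $f_\zeta$ has polar part $P_\zeta$ and is $(w,M)$-bounded, and $\|f\|\leq M\theta^{1-w}$. If $M\leq1$ and $p>n$, then $\|f\|\leq1$.
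\end{lem}
\begin{proof}
The map $\ep\mapsto1-e^{-\ep}$ is an isometric analytic automorphism of the disc $|\ep|<\theta$. So $P_\zeta$ is the polar part of $\sum_{j=1}^wc_{\zeta,j}(1-q/\zeta)^{-j}$ for unique $c_{\zeta,j}\in\mbb Q_p(\zeta)$, and $|c_{\zeta,j}|\leq M\theta^{j-w}$. Put
\[
g_m=\sum_{\zeta\text{ of order }m}\ \sum_{j=1}^wc_{\zeta,j}(1-q/\zeta)^{-j}\ \in\ \Pi_m^{-w}\,\mbb Q_p[q].
\]
Then $\|g_m\|\leq M\theta^{1-w}$. By \eqref{basic-bound}, all expansions of $g_m$ are $(w,M)$-bounded.

As $\Pi_m$ is a unit of $\mbb Z_p[[q]]$, the norm $\|g_m\|$ is the supremum of the absolute values of the Taylor coefficients of $g_m$ at $q=0$. These are traces of uniformly bounded elements. By \eqref{cyclotomic}, $\|g_m\|\to0$ as $m\to\infty$, and $|g_m|_\rho\leq p^w\|g_m\|$ for all $\rho$ when $m\geq p$.

Hence $\sum_m(\log q)^wg_m$ converges in $\mc O$, and $f=\sum_mg_m$ converges for $|\cdot|_\rho$ uniformly in $\rho$. The function $f$ has the required expansions, and $\|f\|\leq\max_m\|g_m\|$.

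If $M\leq1$ and $p>n$, then $\|g_m\|\leq p^{(n-1)/(p-1)}<p$. The Gauss norm of a nonzero element of $\mbb Q_p(q)$ is an integral power of $p$. So $\|g_m\|\leq1$.
\end{proof}

For a matrix series with coefficients in $\mc M$, let $\|\cdot\|$ be the supremum over all entries and all powers of $Q$. A rational function with integer Taylor coefficients at $0$ and a cyclotomic denominator has an integer numerator, so its Gauss norm is at most $1$. Thus (K1) gives
\begin{equation}\label{S-bound}
\|\mbf S\|\lesssim1.
\end{equation}

\subsection{The $q$-Gamma class}

We use the Volkenborn integral $\int_{\mbb Z_p}g(r)\,dr=\lim N^{-1}\sum_{0\leq r<N}g(r)$, where $N$ runs over the powers of $p$ \cite[Chapter 5]{R00}. It converges for locally analytic $g$ with values in a Banach space. It satisfies $\int_{\mbb Z_p}(t+r)^jdr=B_j(t)$ and $\int_{\mbb Z_p}(g(r+1)-g(r))\,dr=g'(0)$.

Let $g(y)=y\log_py-y$ on $\mbb Z_p^\times$ and $g=0$ on $p\mbb Z_p$. The continuous functions $\int_{\mbb Z_p}g(x+r)\,dr$ and $\log_p\Gamma_p(x)$ have the same increments under $x\mapsto x+1$, so they differ by a constant. Differentiating at $x=0$ gives the classical formula
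\begin{equation}\label{gamma-class}
\Gamma_p(T_X)=\exp\Big(\sum_{k=2}^n\lambda_k\ch_k(T_X)\Big),\qquad\lambda_k=(-1)^k(k-2)!\int_{\mbb Z_p^\times}r^{1-k}dr.
\end{equation}

For $k\geq2$ put $\ell_k(y)=(-y\frac d{dy})^{k-2}\frac y{1-y}$. This is an integer polynomial of degree $k-1$ in $1/(1-y)$. The next definition is a version of Koblitz's $q$-Gamma function. It regularises $\prod_i\prod_{p\nmid r}(1-q^re^{-x_i})^{-1}$.

\begin{defn}\label{def-C}
The \textbf{$q$-Gamma class} is
\[
\mbf C(q)=\exp\Big(\sum_{k=2}^n\gamma_k(q)\ch_k(T_X)\Big),\qquad\gamma_k(q)=-\frac1{\log q}\int_{\mbb Z_p^\times}\ell_k(q^r)\,dr.
\]
\end{defn}

\begin{prop}\label{q-gamma}
We have $\gamma_k\in\mc M$ and $\|\gamma_k\|\leq1$, hence $\|\mbf C\|\lesssim1$. The expansions of $\mbf C$ are
\begin{equation}\label{C-expansion}
\mbf C_\zeta=\frac{U_\zeta(\ep)}{U_{\zeta^p}(p\ep)}\quad(\zeta\neq1),\qquad
\mbf C_1=\frac{U_1(\ep)}{U_1(p\ep)}\;\ep^{-\mu}\Gamma_p(T_X)\ep^{\mu}.
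\end{equation}
\end{prop}
\begin{proof}
\emph{Convergence.} Let $\Lambda=\mbb Z_p[[q-1]]$ and $[r]_q=(1-q^r)/(1-q)$. For $r\in\mbb Z_p^\times$, $[r]_q$ is a unit of $\Lambda$, and $h(r)=(1-q)^{k-1}\ell_k(q^r)$ is a polynomial over $\mbb Z[q]$ in $1/[r]_q$. So $h(r)\in\Lambda$, and $h$ is locally analytic in $r$ for each norm $|\cdot|_\rho$. Therefore $\gamma_k\in\mc M$. Since $(1-q^N)/N\to-\log q$, the function $\gamma_k$ is the limit in each $|\cdot|_\rho$ of
\[
\gamma_{k,N}=\frac{a_N}{(1-q)^{k-1}(1-q^N)},\qquad a_N=\sum_{0<r<N,\ p\nmid r}h(r)\in\Lambda.
\]

\emph{The norm.} Clearly $\|\gamma_{k,N}\|\leq1$. Let $N\geq p$. Modulo $[N]_q$ we have $h(r+N)\equiv h(r)$ and $\Pi_{pN}\equiv p$. Hence $a_{pN}-\Pi_{pN}a_N=[N]_qb_N$ with $b_N\in\Lambda$, and
\[
\gamma_{k,pN}-\gamma_{k,N}=\frac{b_N}{(1-q)^k\,\Pi_{pN}}.
\]
For $\zeta$ of order $pN$ we have $b_N(\zeta)=(1-\zeta)^k(1-\zeta^N)^{-1}\Tr\ell_k(\zeta)$. Here $|1-\zeta^N|=\theta$ and $|\ell_k(\zeta)|\leq p^{k-1}$, so $b_N(\zeta)\to0$ by \eqref{cyclotomic}. Since $\Lambda/(\Pi_{pN})=\mbb Z_p[\zeta]$, there is $N_0$ such that $b_N$ lies in the ideal $(p,\Pi_{pN})$ for $N\geq N_0$. Then $|b_N/\Pi_{pN}|_\rho\leq1$, again by \eqref{cyclotomic}. Thus $|\gamma_k-\gamma_{k,N_0}|_\rho\leq\rho^{-k}$ for all $\rho$, and $\|\gamma_k\|\leq1$.

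\emph{The expansions.} At $q=\zeta e^{-\ep}$ we have $-\log q=\ep$. Let $m\geq p$, and write $r=a+mb$ with $0<a<m$, $p\nmid a$ and $b\in\mbb Z_p$. Then $\ell_k(q^r)=-s_{\zeta^a}^{(k-1)}(r\ep)$. Integrating termwise for small $\ep$ gives
\[
(\gamma_k)_\zeta=-\sum_{j\geq0}\frac{(m\ep)^{j-1}}{j!}\sum_{0<a<m,\ p\nmid a}B_j\Big(\frac am\Big)s_{\zeta^a}^{(j+k-1)}(0).
\]
These are the terms of \eqref{U} with $p\nmid a$. The terms with $p\mid a$ form $U_{\zeta^p}(p\ep)$.

For $\zeta=1$ we have instead $\ell_k(q^r)=-s_1^{(k-1)}(r\ep)+(-1)^k(k-2)!\,(r\ep)^{1-k}$. Since $\int_{\mbb Z_p^\times}r^jdr=(1-p^{j-1})B_j(1)$, the first summand contributes $U_1(\ep)/U_1(p\ep)$ to $\mbf C_1$. The second contributes $\lambda_k\ep^{-k}$ to $\gamma_k$, and we conclude by \eqref{gamma-class}.
\end{proof}

\section{\textbf{Degeneration from the $q$-intertwiner to the Frobenius intertwiner}}

\subsection{Local form of the intertwiner}

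Let $\varphi$ be the substitution $q\mapsto q^p$, $\ep\mapsto p\ep$, $Q\mapsto Q^p$. Thus $(\varphi f)_\zeta=\varphi(f_{\zeta^p})$. Put
\[
A_\zeta=U_\zeta(\ep)S_0(m\ep,Q^m),\qquad\Theta_\ep=\ep^{-\mu}\Theta\,\ep^\mu=\sum_w\ep^{-w}\Theta^{[w]}.
\]
By \eqref{C-expansion} and \eqref{homogeneity},
\begin{equation}\label{A-relations}
\mbf C_\zeta\,\varphi(A_{\zeta^p})=A_\zeta\quad(\zeta\neq1),\qquad\mbf C_1\,\varphi(A_1)=A_1\Theta_\ep.
\end{equation}

For any unipotent $G\in(\End H\otimes\mc M)[[Q]]$ define
\begin{equation}
\Psi=\mbf SG,\qquad Y_\zeta=A_\zeta^{-1}\Psi_\zeta,\qquad\mbf F=\Psi^{-1}\,\mbf C\,\varphi(\Psi).
\end{equation}
Their components of weight $w$ depend only on $G^{[1]},\dots,G^{[w]}$. From \eqref{A-relations} we get
\begin{equation}\label{F-local}
\mbf F_\zeta=Y_\zeta^{-1}\varphi(Y_{\zeta^p})\quad(\zeta\neq1),\qquad\mbf F_1=Y_1^{-1}\Theta_\ep\,\varphi(Y_1).
\end{equation}
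Let $V_m$ be as in Lemma \ref{transport} with $\sigma=\tau$. Proposition \ref{factorisation} says that $\mbf S_\zeta=A_\zeta V_mR_\zeta$, that is,
\begin{equation}\label{G-local}
G_\zeta\,Y_\zeta^{-1}\,V_m=R_\zeta^{-1}.
\end{equation}

We also need a local seminorm. Consider series $f=\sum f_{w,l,d}\,\ep^lQ^d$, where $f_{w,l,d}$ has weight $w\geq0$ and $l\geq-w$. Put
\begin{equation}
\loc f=\sup\{\,|f_{w,l,d}|\,\theta^{w+l}\ :\ w+l\leq n-1\,\}.
\end{equation}
It is submultiplicative, because $w+l$ is nonnegative and additive. It is not increased by $\varphi$. Every polar term occurs in the supremum. We have
\begin{equation}\label{constants}
|\tau(0)|\lesssim1,\qquad\loc{U_1^{-1}}\lesssim1.
\end{equation}
Indeed, only finitely many coefficients are involved. By \eqref{tau0} and \eqref{U}, they are integer polynomials in the Chern classes, in $1/n!$, and in the $B_j$ with $j\leq n-1$. All of these are $p$-integral if $p>n$.

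\subsection{Construction of the $q$-intertwiner}

\begin{thm}\label{q-frobenius}
There is a unipotent $G\in(\End H\otimes\mc M)[[Q]]$ with $\|G\|\lesssim1$ such that, for every $w$, the series $(1-q)^w\mbf F^{[w]}$ is a power series in $q-1$ and $Q$ with
\[
\big|(1-q)^w\mbf F^{[w]}\big|\lesssim1,\qquad(1-q)^w\mbf F^{[w]}\big|_{q=1}=\Theta^{[w]}.
\]
\end{thm}
\begin{proof}
We construct $G^{[w]}$ for $w=1,\dots,n$ so that the following hold, uniformly in $\zeta$.
\begin{itemize}
\item[(a)] $Y_\zeta^{[w]}$ is regular, and $G^{[w]}$ has poles of order at most $w$.
\item[(b)] $|\tau^{(w)}|\lesssim1$.
\item[(c)] $\|G^{[w]}\|$, $\loc{G_\zeta^{[w]}}$, $\|\mbf F^{[w]}\|$, $\loc{\mbf F_\zeta^{[w]}}$ and $|\Theta^{[w]}|$ are all $\lesssim1$.
\item[(d)] $\loc{Y_\zeta^{[w]}}\lesssim1$.
\end{itemize}
Assume (a)--(d) in all weights less than $w$.

\emph{Step 1: the choice of $G^{[w]}$, and (a).} The weight $w$ component of \eqref{G-local} shows that
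\[
G_\zeta^{[w]}-Y_\zeta^{[w]}+V_m^{[w]}+W_\zeta\quad\text{is regular.}
\]
Here $W_\zeta$ is a fixed noncommutative integer polynomial in the components of $G_\zeta,Y_\zeta,V_m$ of weight less than $w$. By the induction hypothesis and Lemma \ref{transport}, $\loc{W_\zeta}\lesssim1$. To obtain (a), we must give $G^{[w]}$ the polar part of $-V_m^{[w]}-W_\zeta$ at every $\zeta$. These polar parts are Galois equivariant.

For $w=1$ they vanish. We take $G^{[1]}=0$, and (b) holds because $\tau^{(1)}=0$.

For $w\geq2$ put $t=\tau^{(w)}-\tau^{(w)}(0)$. By Lemma \ref{transport} and \eqref{constants}, the required polar part is
\[
-m^{w-2}\ep^{-1}\big(t(Q^m)*_{Q^m}\big)+P_\zeta,\qquad\loc{P_\zeta}\lesssim1.
\]
Let $G''$ be given by Lemma \ref{mittag-leffler}, applied to each entry of each $Q$-coefficient of the family $P_\zeta$. Then $\|G''\|\lesssim1$ and $\loc{G''_\zeta}\lesssim1$. Put
\[
G^{[w]}=G'+G'',\qquad G'=-\sum_\zeta m^{w-2}\,\frac{t(Q^m)*_{Q^m}}{1-q/\zeta}.
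\]
Since $t(0)=0$, each $Q$-coefficient of $G'$ is a finite sum. So $G'$ is defined although we have no bound for $t$ yet, and (a) holds.

By (a) and \eqref{F-local}, the only pole of $\mbf F^{[w]}$ is $q=1$, and
\begin{equation}\label{leading}
\mbf F_1^{[w]}=\ep^{-w}\Theta^{[w]}+O(\ep^{1-w}).
\end{equation}

\emph{Step 2: proof of (b) for $w\geq2$.} The residue of $\mbf F^{[w]}dq/q$ at $q=1$ is minus the coefficient of $\ep^{-1}$ in $(Y_1^{-1}\Theta_\ep\varphi(Y_1))^{[w]}$. The term $\ep^{-w}\Theta^{[w]}$ does not contribute, because $w\geq2$. The terms containing $Y_1^{[w]}$ are regular and do not contribute either. So the residue involves only components of lower weight, and $\theta^{w-1}$ times its absolute value is $\lesssim1$. It is defined over $\mbb Q_p$, and $\theta^{1-w}<p$ when $p>n$. Hence
\begin{equation}\label{residue}
\big|\Res_{q=1}\mbf F^{[w]}dq/q\big|\lesssim1.
\end{equation}

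Now expand $\mbf F=G^{-1}\mbf S^{-1}\mbf C\,\varphi(\mbf S)\varphi(G)$. By \eqref{S-bound}, Proposition \ref{q-gamma}, the bound for $G''$ and the induction hypothesis,
\begin{equation}\label{F-global}
\big\|\mbf F^{[w]}-(\varphi G'-G')\big\|\lesssim1.
\end{equation}
Each $Q$-coefficient of this difference has finitely many poles. By Lemma \ref{few-poles}(1) and \eqref{residue}, the sum of the residues of $(\varphi G'-G')\,dq/q$ at the roots of unity has absolute value $\lesssim1$.

The coefficients of $\varphi G'-G'$ are rational functions which vanish at $\infty$ and have poles only at $p$-power roots of unity. So this sum is minus the value at $q=0$. Apply that value to $1\in H$ and use $t*1=t$. We obtain
\[
\Big|(1-\varphi)\Big(1+\sum_{i\geq1}(p^i-p^{i-1})\,p^{i(w-2)}\varphi^i\Big)t\Big|\lesssim1.
\]
The operator here lies in $1+\varphi\,\mbb Z[[\varphi]]$, and so does its inverse. Such operators act on $Q$-series without constant term and do not increase $|\cdot|$. Thus $|t|\lesssim1$, and (b) follows from \eqref{constants}.

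\emph{Step 3: proof of (c).} By (b), Lemma \ref{mittag-leffler} now applies to the polar parts of $G'$, and the function constructed there is $G'$ itself. So $\|G^{[w]}\|\lesssim1$ and $\loc{G^{[w]}_\zeta}\lesssim1$. Expanding $\mbf F$ as above gives $\|\mbf F^{[w]}\|\lesssim1$, also for $w=1$. Lemma \ref{few-poles}(2) then gives
\begin{equation}\label{F-bound}
\big|(1-q)^w\mbf F^{[w]}\big|\lesssim1,\qquad\loc{\mbf F_\zeta^{[w]}}\lesssim1.
\end{equation}
By \eqref{leading}, $|\Theta^{[w]}|\lesssim1$.

\emph{Step 4: proof of (d).} Take the weight $w$ components of $Y_1\mbf F_1=\Theta_\ep\varphi(Y_1)$ and of $Y_\zeta\mbf F_\zeta=\varphi(Y_{\zeta^p})$ for $\zeta\neq1$. By (c) and the induction hypothesis, there is $M\lesssim1$ such that
\begin{equation}\label{telescope}
\loc{Y_\zeta^{[w]}-\varphi(Y_{\zeta^p}^{[w]})}\leq M\qquad\text{for all }\zeta.
\end{equation}
At $Q=0$ we have $Y_1=U_1^{-1}G_1$, so $\loc{[Y_1^{[w]}]_0}\lesssim1$ by \eqref{constants} and (c). The remaining part $y=Y_1^{[w]}-[Y_1^{[w]}]_0$ equals the $Q$-adically convergent sum $\sum_{i\geq0}\varphi^i(y-\varphi y)$. Hence $\loc y\leq M$. Finally, \eqref{telescope} and induction on the order of $\zeta$ give
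\[
\loc{Y_\zeta^{[w]}}\leq\max\big(M,\loc{Y_1^{[w]}}\big).
\]
This proves (d) and completes the induction. The theorem follows from (c), \eqref{F-bound} and \eqref{leading}.
\end{proof}

\section{\textbf{The $p$-adic Gamma conjecture}}

\subsection{Boundedness and the Fontaine--Laffaille structure}

\begin{thm}\label{gamma-conjecture}
For every prime $p$, the Frobenius intertwiner with constant term $\Gamma_p(T_X)p^{-\mu}$ and its inverse have entries in $\mbb Z_p[[Q]][1/p]$.
\end{thm}
\begin{proof}
Theorem \ref{q-frobenius} gives $|\Theta|\lesssim1$. Since $\Theta^{-1}=\sum_{i=0}^n(1-\Theta)^i$, we also have $|\Theta^{-1}|\lesssim1$. Now apply Lemma \ref{theta}.
\end{proof}

Let $\mc E=(H_{\mbb Z}\otimes\mbb Z_p)[[Q]]$, and let $\mathrm{Fil}^i\mc E$ be the part on which $\mu\leq n-i$.

\begin{thm}\label{fontaine-laffaille}
Let $p>n$. Then $\Phi p^\mu\in GL(\mc E)$, and $(\mc E,\nabla,\mathrm{Fil},p^n\Phi)$ is a Fontaine--Laffaille module with logarithmic connection. That is, $\nabla_D\mathrm{Fil}^i\mc E\subset\mathrm{Fil}^{i-1}\mc E$, the map $p^n\Phi:\varphi^*\mc E\to\mc E$ is horizontal, and
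\begin{equation}
\sum_{i=0}^np^{-i}\,p^n\Phi(\varphi^*\mathrm{Fil}^i\mc E)=\mc E.
\end{equation}
\end{thm}
\begin{proof}
For $p>n$ the bounds above say that $\Theta=\Phi p^\mu$ lies in $GL(\mc E)$. The operator $D*_Q$ has weight $1$ and is integral by Theorem \ref{primary}, which gives the first property. Horizontality is \eqref{frob-eq}. Finally $p^n\Phi=\Theta p^{n-\mu}$, and $\sum_ip^{n-\mu-i}\,\mathrm{Fil}^i\mc E=\mc E$.
\end{proof}

\subsection{Extension to the whole cohomology}

The formula of Lemma \ref{theta} also defines $\Theta$ on $H^{odd}(X,\mbb Q_p)$.

\begin{cor}
On $H^{odd}(X)$ the series $\Theta^{\pm1}$ have bounded denominators for all $p$, and are $p$-integral for $p>n+1$.
\end{cor}
\begin{proof}
Let $E$ be an elliptic curve. Genus zero maps to $E$ are constant and unobstructed, and $T_E$ is trivial. So $\Theta_{X\times E}=\Theta_X\otimes1$. Apply the two theorems to $X\times E$ and restrict to the summand $H^{odd}(X)\otimes H^1(E)$.
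\end{proof}

\subsection{The septic fivefold}\label{example}

We end with an example in which boundedness detects the Gamma class. Let $X\subset\mbb P^6$ be a smooth hypersurface of degree $7$ with hyperplane class $h$. Put $N_d=\langle h,h^3\rangle_{0,2,d}=([S^{[1]}]_dh^3,h)$. Then $N_1=1009792=2^7\cdot7^3\cdot23$ \cite{GMP95}. Let $p>7$ and $p\neq23$. The integrality of $\Theta^{[1]}=p^{-1}S^{[1]}(Q^p)-S^{[1]}(Q)$ gives $p^iN_{p^i}\equiv N_1\pmod p$. So $S^{[1]}h^3$ has unbounded denominators.

Let $\Phi'$ be the intertwiner with constant term $(1+\beta)\Gamma_p(T_X)p^{-\mu}$, where $\beta\in H_{\geq3}\otimes\mbb Q_p$. Then $\Phi'\Phi^{-1}=S^{-1}(1+\beta)S$, and its weight $4$ component sends $1$ to $\beta^{(4)}-S^{[1]}\beta^{(3)}$. By Theorem \ref{gamma-conjecture}, $\Phi'$ can have bounded denominators only if $\beta^{(3)}=0$. Thus the coefficient $\lambda_3$ of $\ch_3(T_X)$ in \eqref{gamma-class}, which is a rational multiple of $\zeta_p(3)$, cannot be changed.

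\end{document}
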